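\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\mult}{mult}

\title[Arithmetic degrees on Calabi--Yau threefolds]{On the Kawaguchi--Silverman conjecture for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{automorphism, Calabi--Yau threefold, arithmetic degree, numerical dimension}
\subjclass[2020]{37P55, 14J32, 11G50}

\begin{document}

\begin{abstract}
We prove the Kawaguchi--Silverman conjecture for all automorphisms of Calabi--Yau threefolds. The main step holds in every dimension: if the canonical class is trivial, an infinite orbit whose heights grow subexponentially starts on a curve whose images have polynomially bounded degrees.
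\end{abstract}

\maketitle

\section{Introduction}

An automorphism $f$ of a smooth projective variety $X$ over $\overline{\Q}$ makes heights grow at most exponentially. More precisely, if $h\geq 1$ is an ample height, the \textit{arithmetic degree}
$$\alpha_f(x):=\lim_{n\to\infty}h(f^n(x))^{1/n}$$
exists for every $x\in X(\overline{\Q})$ and is at most the first dynamical degree $\lambda_1(f)$ \cite{KS2}. Kawaguchi and Silverman \cite{KS1} conjectured that equality holds when the forward orbit of $x$ is Zariski dense. This is known for surfaces \cite{Kaw,KS3}, abelian varieties \cite{KS2,Sil} and hyperk\"ahler manifolds \cite{LS}, and when $\lambda_1(f)>\lambda_2(f)$ \cite{MW}. It is also known for non-invertible surjective endomorphisms of smooth threefolds \cite{MZ}. Among threefolds with numerically trivial canonical class, the remaining case is that of \textit{Calabi--Yau threefolds}, the simply connected ones. Here Lesieutre and Satriano \cite{LS} proved the conjecture under the assumption that $c_2(X)$ is either positive on all nonzero nef classes or zero on a nonzero semiample divisor. We remove this assumption:

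\begin{thm}\label{cy}
Let $X$ be a Calabi--Yau threefold over $\overline{\Q}$ and $f\in\Aut(X)$. If the forward orbit of $x\in X(\overline{\Q})$ is Zariski dense, then $\alpha_f(x)=\lambda_1(f)$.
\end{thm}

Consequently the conjecture holds for every surjective endomorphism of a smooth projective threefold with $K_X\equiv0$. The assumption of \cite{LS} is not a formal consequence of the semiampleness of nef line bundles announced in \cite{OAI}, because the nef classes that $f$ provides are irrational.

These classes are the leading eigenclasses $\theta_+$ and $\theta_-$ of $f$ and $f^{-1}$. The proofs for surfaces and hyperk\"ahler manifolds use the bigness of $\theta_++\theta_-$, which can fail on a threefold. We start instead from the idea of Bayraktar \cite{Bay} of comparing the numerical dimension of nef eigenclasses with the dynamical degrees of $f$ and $f^{-1}$. He showed that in a criterion for zero entropy, numerical dimension $\dim X-1$ can replace bigness. On a threefold $\theta_++\theta_-$ always has numerical dimension at least $2$. We deduce that in a counterexample to Theorem \ref{cy} the heights along the orbit would grow at most linearly.

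Our second result deals with such orbits. Call a curve $C\subset X$ \textit{slow} if the degree of $f^n(C)$, $n\in\Z$, is bounded by a polynomial in $|n|$.

\begin{thm}\label{slow}
Let $X$ be a smooth projective variety over $\overline{\Q}$ and $f\in\Aut(X)$. Let $x\in X(\overline{\Q})$ be a non-periodic point with $\alpha_f(x)=1$, and suppose that
\begin{equation}\label{sublinear}
\limsup_{n\to+\infty}\frac{h_{K_X}(f^n(x))}{n}\leq0.
\end{equation}
Then $x$ lies on a slow curve.
\end{thm}

Condition \eqref{sublinear} is automatic when $K_X$ is torsion. The proof uses an interpolation determinant, in the tradition of Laurent \cite{Lau}, Bombieri--Pila \cite{BP}, Heath-Brown \cite{HB} and Bost \cite{Bost}. The determinant is small because part of the orbit lies on a $p$-adic arc, as in \cite{BGT,Poo}; compare the height gap theorem of \cite{BGS}. It is nonzero because of a lower bound for Seshadri constants. For the role of these constants in Diophantine approximation see \cite{MR}.

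\section{Preliminaries}

Let $X\subset\PP^r$ be a smooth projective variety of dimension $k$ over $\overline{\Q}$, with hyperplane class $H$. Subvarieties and curves are irreducible, and degrees refer to $H$. We write $N^1(X)$ and $N_1(X)$ for the dual real vector spaces of divisors and $1$-cycles modulo numerical equivalence, and fix norms on them. An effective $1$-cycle $z$ satisfies $\|z\|=O(H\cdot z)$. The \textit{numerical dimension} of a nef class $\theta$ is the largest $d$ with $\theta^d\cdot H^{k-d}>0$.

For a divisor $D$ we denote by $h_D$ a Weil height. If $D$ is big, then every height is $O(\max(1,h_D))$ outside a proper closed subset, and $h_D$ is bounded below there.

The next three facts are the Hodge index theorem, Siu's inequality \cite[Theorem 2.2.15]{Laz}, and the cone and base point free theorems \cite[Chapter 3]{KM}.

\begin{prop}\label{facts}
Let $k=3$.
\begin{itemize}
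\item[(1)] The form $(u,u')\mapsto A\cdot u\cdot u'$ on $N^1(X)$ has at most one positive eigenvalue if $A$ is nef, and is moreover non-degenerate if $A$ is ample.
\item[(2)] If $A,B$ are nef and $A^3>3A^2\cdot B$, then $A-B$ is big.
\item[(3)] Suppose that $K_X=0$. A big class is negative on only finitely many extremal rays of the closed cone of curves, and each of these is spanned by a curve. A nef and big divisor is semiample.
\end{itemize}
\end{prop}

\subsection{Arithmetic dynamics of automorphisms}
Let $f\in\Aut(X)$. The degree $\lambda_1(f)$ is the spectral radius of $f^*$ on $N^1(X)$, and on a threefold $\lambda_2(f)=\lambda_1(f^{-1})$. Since $\det f^*=\pm1$, we have $\lambda_1(f)>1$ exactly when $\lambda_1(f^{-1})>1$. By \cite{Bir} there are nonzero nef classes $\theta_\pm$ with
$$f^*\theta_+=\lambda_1(f)\theta_+,\qquad (f^{-1})^*\theta_-=\lambda_1(f^{-1})\theta_-.$$
Intersection numbers are invariant under $f$. So a product of $k$ generalized eigenvectors of $f^*$ vanishes unless the product of their eigenvalues is $1$.

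\begin{thm}[\cite{BGT}, see also \cite{Poo}]\label{arc}
Let $X$, $f$ and $x$ be defined over a number field $F$.
\begin{itemize}
\item[(1)] For infinitely many finite places $\pp$ of $F$ there is $q\geq1$ such that $j\mapsto f^{qj}(x)$ extends to an analytic map $\Z_p\to X(F_\pp)$, where $p$ is the prime below $\pp$.
\item[(2)] If the forward orbit of $x$ is Zariski dense, it meets each proper closed subset in a finite set.
\end{itemize}
\end{thm}

We shall use two known cases of the conjecture:

\begin{thm}\label{known}
The equality $\alpha_f(x)=\lambda_1(f)$ holds for all $f\in\Aut(X)$ and all $x$ with Zariski dense forward orbit in the following cases:
\begin{itemize}
\item[(1)] $X$ is a surface \cite{Kaw,KS3};
\item[(2)] $X$ is a Calabi--Yau threefold with a nonzero semiample divisor $L$ such that $c_2(X)\cdot L=0$ \cite{LS}.
\end{itemize}
\end{thm}

\section{Proofs of Theorem \ref{cy} and Theorem \ref{slow}}

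We first deduce Theorem \ref{cy} from Theorem \ref{slow}. When $X$ is a threefold and $\lambda_1(f)>1$, we put
$$\theta:=\theta_++\theta_-\in N^1(X),\qquad \gamma:=\theta_+\cdot\theta_-\in N_1(X).$$
Then $f^*\gamma=(\lambda_1(f)/\lambda_2(f))\gamma$. The first lemma follows the argument of \cite[Theorem 1.2]{Bay}, which rests on a lemma of Dinh and Sibony \cite{DS}.

\begin{lem}\label{big}
Let $k=3$ and $\lambda_1(f)>1$. Then $H\cdot\gamma>0$. If $\theta^3=0$, then $\theta^2=2\gamma$, and for every $w\in N^1(X)$ with $w\cdot\gamma>0$ the class $w+s\theta$ is big for all large $s$.
\end{lem}

\begin{proof}
The nef classes $\theta_\pm$ are not proportional, so $H\cdot\gamma>0$ by Proposition \ref{facts}(1). Suppose $\theta^3=0$. Then all triple products of $\theta_\pm$ vanish, so these classes span a totally isotropic plane for the form $\theta_+\cdot u\cdot u'$. This form has at most one positive eigenvalue, hence the plane meets its kernel. In other words $a\theta_+^2+b\gamma=0$ for some $(a,b)\neq(0,0)$. The classes $\theta_+^2$ and $\gamma\neq0$ lie in different eigenspaces of $f^*$, so $b=0$ and $\theta_+^2=0$. In the same way $\theta_-^2=0$. Finally, write $w=A-B$ with $A,B$ ample. Then
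$$(A+s\theta)^3-3(A+s\theta)^2\cdot B=6s^2\,w\cdot\gamma+O(s),$$
and Proposition \ref{facts}(2) applies.
\end{proof}

Let $W\subset N^1(X)$ be the real subspace underlying the sum of the generalized eigenspaces of $f^*$ with eigenvalues of modulus $1$.

\begin{lem}\label{neutral}
Let $k=3$ and $\lambda_1(f)=\lambda_2(f)=\lambda>1$. Then $\theta^3=0$, and the operators $(f^n)^*|_W$, $n\in\Z$, are uniformly bounded.
\end{lem}

\begin{proof}
No product of three numbers $\lambda^{\pm1}$ equals $1$, so $\theta^3=0$.

Next we recall why the subspace $E$ belonging to the eigenvalues of modulus greater than $\sqrt\lambda$ is the line $\R\theta_+$ (see \cite{Tru}). If $\dim E\geq2$, there are unit vectors $u_n\in E$ with $H^2\cdot(f^n)^*u_n=0$. The Hodge index theorem gives a constant $c>0$ with
$$c\|(f^n)^*u_n\|^2\leq|H\cdot((f^n)^*u_n)^2|=|(f^{-n})^*H\cdot u_n^2|\leq\lambda^{n+o(n)}$$
as $n\to+\infty$, contrary to the definition of $E$. Similarly, the eigenvalues of modulus less than $1/\sqrt\lambda$ contribute only $\R\theta_-$.

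Let $W_0=\{w\in W: w\cdot\gamma=0\}$. For $w\in W$, the class $\theta_+\cdot w$ pairs to zero with all generalized eigenspaces except possibly $\R\theta_-$. Hence $\theta_+\cdot w=0$ for $w\in W_0$, and likewise $\theta_-\cdot w=0$. As $H\cdot\theta^2>0$, the form $H\cdot w^2$ is negative definite on $W_0$.

Let $A$ be an ample class, $\eta$ its component in $W$, and $\eta_n=(f^n)^*\eta$. The previous paragraph applies with $A$ in place of $H$, and $A\cdot w^2=\eta\cdot w^2$ for $w\in W$. Since $\gamma$ is invariant, $\eta_n-\eta\in W_0$. Therefore, for some $c>0$,
$$c\|\eta_n-\eta\|^2\leq|\eta\cdot(\eta_n-\eta)^2|=|\eta_{-n}\cdot\eta^2-2\eta_n\cdot\eta^2+\eta^3|.$$
Thus $b_n=\max(\|\eta_n\|,\|\eta_{-n}\|)$ satisfies $b_n^2=O(b_n+1)$ and is bounded. The classes $\eta$ span $W$ as $A$ varies.
\end{proof}

The next lemma holds in any dimension.

\begin{lem}\label{family}
Suppose that $x$ has Zariski dense forward orbit and lies on a curve $C$ such that $\deg f^n(C)$ is bounded. Then for some $a\geq1$ and $b\geq0$, the closure $B$ of $\{[f^{an+b}(C)]:n\geq0\}$ in the Hilbert scheme of $X$ is an irreducible projective variety on which $f^a$ induces an automorphism. The universal family $\mathcal U\subset B\times X$ is irreducible, has integral general fibre over $B$, and maps onto $X$.
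\end{lem}

\begin{proof}
The curves $f^n(C)$ are isomorphic and have bounded degree. So they have finitely many Hilbert polynomials, and all the closures in question are projective. Choose $(a,b)$ so that $B$ is minimal for inclusion. Then $f^a(B)=B$. An iterate of $f^a$ fixes every component of $B$, so $B$ is irreducible by minimality. The family is flat and has an integral fibre. Hence its general fibre is integral and $\mathcal U$ is irreducible. The image of $\mathcal U$ contains infinitely many points of the orbit, so it equals $X$ by Theorem \ref{arc}(2).
\end{proof}

\begin{prop}\label{equal}
Let $X$ be a smooth projective threefold with $H^1(X,\OO_X)=0$. Suppose that $\lambda_1(f)=\lambda_2(f)=\lambda>1$ and $K_X\cdot\gamma\leq0$. If $x$ has Zariski dense forward orbit, then $\alpha_f(x)=\lambda$.
\end{prop}

\begin{proof}
Put $x_n=f^n(x)$ for $n\geq0$ and assume that $\alpha_f(x)<\lambda$. Since $H^1(X,\OO_X)=0$, we may choose heights $h_w$ depending linearly on $w\in N^1(X)$. They define vectors $\mathbf h_n\in N_1(X)$ with $w\cdot\mathbf h_n=h_w(x_n)$, and
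\begin{equation}\label{recursion}
\mathbf h_{n+1}=f_*\mathbf h_n+O(1).
\end{equation}
It follows that $h_{\theta_-}(x_n)=O(1)$ and $h_{\theta_+}(x_n)=c\lambda^n+O(1)$ for some $c\in\R$. Our assumption gives $c=0$, so $h_\theta(x_n)$ is bounded. By Lemmas \ref{big} and \ref{neutral} and Theorem \ref{arc}(2), we obtain
\begin{equation}\label{below}
\inf_{n\geq0}h_w(x_n)>-\infty\quad\text{whenever }w\cdot\gamma>0.
\end{equation}

Let $\epsilon>0$. Taking $w=(1+\epsilon)H-f^*H$ in \eqref{below} gives
$$h_H(x_{n+1})\leq(1+\epsilon)h_H(x_n)+O_\epsilon(1).$$
Hence $\alpha_f(x)=1$, and $\mathbf h_n$ grows subexponentially. Split \eqref{recursion} according to whether the eigenvalues have modulus greater than, less than or equal to $1$. The first component of $\mathbf h_n$ is bounded, since otherwise it would grow exponentially. The second is bounded by contraction, and the third is $O(n)$ by Lemma \ref{neutral}. Thus $h_H(x_n)=O(n)$. Taking $w=\epsilon H-K_X$ in \eqref{below} and letting $\epsilon\to0$ now gives \eqref{sublinear}.

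By Theorem \ref{slow}, the point $x$ lies on a slow curve $C$. The class of $C$ annihilates the generalized eigenspaces whose eigenvalues are off the unit circle. So $\theta\cdot C=0$, and $\deg f^n(C)$ is bounded by Lemma \ref{neutral}. Let $a,b,B,\mathcal U$ be as in Lemma \ref{family}.

We claim that $\dim B=2$. Otherwise $\dim B\geq3$, and through a general point $y\in X$ passes a complete one-parameter subfamily with integral general member. It sweeps out a surface $S\ni y$. On a resolution of its total space, the pullback of $\theta$ is nef and has degree zero on a fibre $\Phi$ and on a multisection $\Sigma$ contracted to $y$. Since $(\Sigma+t\Phi)^2>0$ for large $t$, this pullback is numerically trivial. Hence $H\cdot\theta\cdot S=0$. The classes of all such surfaces $S$ lie in a subspace on which $H\cdot u^2$ is negative definite, and $H\cdot S\cdot S'\geq0$ for $S\neq S'$. A family of nonzero vectors in a Euclidean space with pairwise non-positive inner products is finite. So there are only finitely many surfaces $S$, which is absurd because $y$ is general.

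Thus $\mathcal U\to X$ is generically finite. Let $g$ be the automorphism induced by $f^a$ on the minimal resolution $\tilde B$ of $B$. The product formula for dynamical degrees \cite{DN}, applied to the two projections of $\mathcal U$, gives $\lambda_1(g)=\lambda^a$. The points $[f^{an+b}(C)]$ lift to a Zariski dense orbit of $g$, which has arithmetic degree $\lambda^a>1$ by Theorem \ref{known}(1). On the other hand the pullback of $H$ to $\mathcal U$ is big. By Theorem \ref{arc}(2), the heights along this orbit are therefore $O(\max(1,h_H(x_{an+b})))=O(n)$. This is a contradiction.
\end{proof}

\begin{prop}\label{unequal}
If a Calabi--Yau threefold $X$ has an automorphism $f$ with $\lambda_1(f)\neq\lambda_2(f)$, then $c_2(X)\cdot L=0$ for some nef and big divisor $L$.
\end{prop}

\begin{proof}
Both dynamical degrees exceed $1$. Let $E\subset N^1(X)$ be the subspace belonging to the eigenvalues of $f^*$ that are not roots of unity. It is defined over $\Q$ and contains $\theta$. Every class in $N_1(X)$ fixed by an iterate of $f$ annihilates $E$, and in particular $c_2(X)$ does.

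We first find a nef and big class in $E$. If $\theta^3>0$, take $\theta$. Suppose $\theta^3=0$. The eigenvalue of $\gamma$ is positive and different from $1$, so there is $u\in E$ with $u\cdot\gamma>0$. By Lemma \ref{big} we may add a multiple of $\theta$ and assume that $u$ is big. By Proposition \ref{facts}(3), the class $u+s\theta$ is nef for large $s$, unless some extremal ray is spanned by a curve class $z$ with $\theta\cdot z=0$ and $u\cdot z<0$.

Suppose that $z$ exists, and put $z_n=(f^n)_*z$ for $n\in\Z$. No iterate of $f$ fixes $z$, because $u\cdot z\neq0$. So the lattice vectors $z_n$ span pairwise distinct extremal rays, all annihilated by $\theta$. If $w\cdot\gamma>0$, then Lemma \ref{big} and Proposition \ref{facts}(3) give $w\cdot z_n\geq0$ for all but finitely many $n$. Consequently $z_n/\|z_n\|\to\gamma/\|\gamma\|$ as $|n|\to\infty$, and
$$\lim_{n\to\pm\infty}\frac{\|z_{n+1}\|}{\|z_n\|}=\frac{\lambda_2(f)}{\lambda_1(f)}\neq1.$$
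Then $z_n\to0$ in one of the two directions, which is impossible for nonzero lattice vectors.

So $E$ contains a nef and big class. It lies in the convex hull $P$ of finitely many rational big classes. By Proposition \ref{facts}(3), nefness on $P$ is defined by finitely many rational linear inequalities. Hence the nef classes in $P\cap E$ form a non-empty rational polytope, and we take for $L$ a multiple of a vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cy}]
If $\lambda_1(f)=1$ there is nothing to prove. If $\lambda_1(f)=\lambda_2(f)>1$, apply Proposition \ref{equal}. In the remaining case the divisor of Proposition \ref{unequal} is semiample, and Theorem \ref{known}(2) applies.
\end{proof}

We turn to Theorem \ref{slow}, so $k$ is now arbitrary. For $m\geq1$ consider the very ample divisor
$$L_m:=\sum_{i=-m}^{m}(f^i)^*H.$$
The classes $L_m-H$ and $L_{m+1}-L_m$ are nef. So is $\Lambda^mH-L_m$, for a constant $\Lambda$ independent of $m$. In the next two lemmas all constants depend only on $X$, $H$ and $f$.

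\begin{lem}\label{liouville}
There are $c>0$, $e\geq0$ and $\mu>1$ with the following property. If $y$ lies on no slow curve and $V\ni y$ is a subvariety of dimension $d\geq1$, then
$$L_m^d\cdot V\geq c\,\mu^m(\deg V)^{-e}\qquad\text{for all }m\geq1.$$
\end{lem}

\begin{proof}
Fix a Jordan basis for $f^*$ whose coordinates, in an integral basis of $N^1(X)$, are algebraic integers in a number field of degree $e+1$. Cut $V$ by $d-1$ general hyperplanes through $y$. This gives an effective integral $1$-cycle $z$ of degree $\deg V$ with a component through $y$. That component is not slow, so the degrees of $(f^n)_*z$, $n\in\Z$, are not polynomially bounded. Hence $u\cdot z\neq0$ for a basis vector $u$ whose eigenvalue $\xi$ has $|\xi|\neq1$. Taking $u$ to be the first such vector in its Jordan chain, we have
$$u\cdot(f^n)_*z=\xi^n(u\cdot z)\qquad(n\in\Z).$$
The nonzero algebraic integer $u\cdot z$ has all its conjugates of size $O(\deg V)$. Its norm is at least $1$ in absolute value, so $|u\cdot z|\geq c'(\deg V)^{-e}$. On the other hand $(f^n)_*z$ is effective, so $|u\cdot(f^n)_*z|=O((f^n)^*H\cdot z)$. Choose $n=\pm m$ with $|\xi^n|>1$, and use $L_m^d\cdot V\geq L_m\cdot z$.
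\end{proof}

This volume estimate yields a lower bound for Seshadri constants. The argument is a descent of the kind used in zero estimates.

\begin{lem}\label{seshadri}
There is $a>0$ with the following property. Let $y$ lie on no slow curve, let $\delta\geq2$ be an integer, and let $m\geq a\log\delta$. Then $L_m\cdot C\geq\delta\mult_yC$ for every curve $C$ through $y$.
\end{lem}

\begin{proof}
Suppose that $L_m\cdot C<\delta\mult_yC$. We construct subvarieties
$$X=V_k\supset V_{k-1}\supset\dots\supset V_1=C,\qquad\dim V_d=d,\quad\deg V_d\leq\delta^{O(1)}.$$
Assume that $V=V_d\supset C$ has been found. By Lemma \ref{liouville} there is a positive integer $l=O(\log\delta)$ with
\begin{equation}\label{volume}
D:=L_l^d\cdot V\geq2^{d+2}d!\,\delta^d\deg V.
\end{equation}
Moreover $D\leq\Lambda^{ld}\deg V\leq\delta^{O(1)}$. There are only $k$ steps and the implied constants do not involve $a$, so we may fix $a$ such that $l\leq m$ at every step. If $d=1$, then $V=C$, and \eqref{volume} gives $L_m\cdot C\geq\delta\deg C\geq\delta\mult_yC$, a contradiction.

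Let $d\geq2$ and $t=2D$. Embed $V$ by $L_l$ and project it birationally onto a hypersurface of degree $D$ in $\PP^{d+1}$. This shows that the restrictions to $V$ of the sections of $tL_l$ span a space of dimension at least
$$\binom{t+d+1}{d+1}-\binom{t-D+d+1}{d+1}\geq\frac{D^{d+1}}{d!}.$$
On the other hand, forms of degree $t\delta$ on $\PP^r$ surject onto $\OO_{V,y}/\mm_y^{t\delta}$. The degree of a non-degenerate variety exceeds its codimension. Applying this to the Veronese image of $V$, we get
$$\dim\OO_{V,y}/\mm_y^{t\delta}\leq(t\delta)^d\deg V+d\leq2^{d+1}D^d\delta^d\deg V<\frac{D^{d+1}}{d!}.$$
So some section $s$ of $tL_l$ restricts to a nonzero section on $V$ that lies in $\mm_y^{t\delta}$. Since $tL_l\cdot C<t\delta\mult_yC$, it vanishes on $C$. Let $V_{d-1}$ be a component of $V\cap\{s=0\}$ containing $C$. Its degree is at most $tL_l\cdot H^{d-1}\cdot V\leq2D^2\leq\delta^{O(1)}$, as required.
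\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
Assume that $x$ lies on no slow curve. Then $k\geq2$, and no point of the orbit of $x$ lies on a slow curve.

\smallskip
\noindent\textit{Metrics.}
Let $F$ be a number field over which $X\subset\PP^r$, $f$ and $x$ are defined. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\Q$, put $n_v=[F_v:\Q_v]/[F:\Q]$, and let $\C_v$ be a completed algebraic closure of $F_v$. Choose a finite set $S$ of places, containing the archimedean ones, such that the closure of $X$ in $\PP^r$ over the $S$-integers is smooth and $f$ extends to an automorphism of it.

Give $K_X$ the model metric for $v\notin S$, and any continuous metric over $X(F_v)$ for $v\in S$. Give $H$ the metric $\|X_i\|_v=|X_i|_v/\max_j|X_j|_v$, where $X_0,\dots,X_r$ are the homogeneous coordinates. Give $L_m$ the product of the pulled-back metrics. We compute heights on $X(F)$ with these metrics. This changes $h_{K_X}$ by a bounded function, and it gives
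$$h_{L_m}(y)=\sum_{|i|\leq m}h_H(f^i(y)).$$

\smallskip
\noindent\textit{The arc.}
By Theorem \ref{arc}(1) there are $\pp\notin S$, $q\geq1$ and an analytic map $\varphi:\Z_p\to X(F_\pp)$ with $\varphi(j)=f^{qj}(x)$. Since $x$ is not periodic, $\varphi'(j)\neq0$ for some integer $j\geq0$. Moving $x$ along its orbit, we may assume $\varphi'(0)\neq0$. The inverse function theorem then gives analytic coordinates $(u,z_2,\dots,z_k)$ at $x$ in which $\varphi$ locally parametrizes the $u$-axis. After rescaling, they identify a neighbourhood of $x$ inside its residue class with the closed unit polydisc of $\C_\pp^k$. Multiplying $q$ by a power of $p$, we arrange that all the points $y_j:=f^{qj}(x)$ have coordinates
\begin{equation}\label{axis}
(u_j,0,\dots,0)\quad\text{with}\quad|u_j|_\pp\leq p^{-1}.
\end{equation}
From now on constants may depend on all these choices, but not on the integers $N,m,\tau,\ell$ introduced next.

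\smallskip
\noindent\textit{The determinant.}
Let $N,m,\tau$ be positive integers with
\begin{equation}\label{parameters}
m\geq a\log(2N\tau),
\end{equation}
where $a$ is given by Lemma \ref{seshadri}. Put $L=L_m$, and let $j$ run over $N<j\leq2N$. Blow up the $N$ distinct points $y_j$, with exceptional divisors $E_j$. By Lemma \ref{seshadri} each class $L-2N\tau E_j$ is nef \cite[Proposition 5.1.5]{Laz}. Their average $L-2\tau\sum E_j$ is nef, so $L-\tau\sum E_j$ is ample. Let $\ell$ be large and $T=\ell\tau$. By Serre vanishing, the map
$$H^0(X,L^\ell)\longrightarrow\bigoplus_jJ_j,\qquad J_j:=L^\ell\otimes\OO_{X,y_j}/\mm_{y_j}^T,$$
is surjective. Also $H^0(X,L^\ell)$ is spanned by the products $\prod_{|i|\leq m}M_i\circ f^i$, where the $M_i$ are monomials of degree $\ell$ in $X_0,\dots,X_r$. Set
$$\rho=\dim J_j=\binom{T+k-1}{k},\qquad\kappa=\frac{\rho(T-1)}{k+1},\qquad R=N\rho.$$
Choose $R$ such products $s_1,\dots,s_R$ whose images form a basis of $\bigoplus J_j$, and let $\Delta$ be the exterior product of these images.

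The graded pieces of $J_j$ are the spaces $L^\ell|_{y_j}\otimes\operatorname{Sym}^t\Omega^1_X|_{y_j}$ with $t<T$. Hence $\det J_j$ is canonically the fibre of $L^{\ell\rho}\otimes K_X^\kappa$ at $y_j$. So $\Delta$ is a nonzero $F$-rational element of the tensor product of these fibres, and
\begin{equation}\label{product}
\sum_j\big(\ell\rho\,h_L(y_j)+\kappa\,h_{K_X}(y_j)\big)=-\sum_vn_v\log\|\Delta\|_v.
\end{equation}

Because the identification is canonical, we may compute $\|\Delta\|_v$ in local coordinates and frames that depend on $v$. As a frame of $L^\ell$ at $y_j$ take $\sigma_j=\prod_{|i|\leq m}(Y_{ij}\circ f^i)^\ell$, where $Y_{ij}$ is a homogeneous coordinate of maximal absolute value at $f^i(y_j)$. Then $\|\sigma_j(y_j)\|_v=1$. Given analytic coordinates $z^{(j)}$ centred at $y_j$, we have
\begin{equation}\label{local}
\|\Delta\|_v=|\det\mathcal M|_v\prod_j\|dz_1^{(j)}\wedge\dots\wedge dz_k^{(j)}(y_j)\|_v^{\kappa}.
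\end{equation}
Here $\mathcal M$ is the $R\times R$ matrix of the Taylor coefficients of order less than $T$ of the functions $s_\nu/\sigma_j$ at the points $y_j$.

\smallskip
\noindent\textit{Places outside $S$.}
Use \'etale coordinates on the smooth model. The functions $s_\nu/\sigma_j$ are regular on the model along the section defined by $y_j$, so their Taylor coefficients are integral. The volume forms in \eqref{local} have norm $1$. Hence
\begin{equation}\label{good}
\log\|\Delta\|_v\leq0.
\end{equation}

\smallskip
\noindent\textit{Places in $S$.}
Cover the compact set $X(F_v)$ by finitely many analytic charts, and translate them to get coordinates centred at each $y\in X(F_v)$. The associated volume forms have bounded norm at $y$. Write $P(y,\epsilon)\subset X(\C_v)$ for the polydisc of radius $\epsilon$ in these coordinates. By compactness there are $\epsilon_0\leq1$ and $\Lambda_v>1$, independent of $y$, such that:
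\begin{itemize}
\item[(i)] $|X_i/Y|_v\leq2$ on $P(y,\epsilon_0)$ for all $i$, whenever $Y$ is a homogeneous coordinate of maximal absolute value at $y$;
\item[(ii)] $f^{\pm1}(P(y,\epsilon))\subset P(f^{\pm1}(y),\Lambda_v\epsilon)$ for $\epsilon\leq\epsilon_0/\Lambda_v$.
\end{itemize}
Thus $|s_\nu/\sigma_j|_v\leq2^{(2m+1)\ell}$ on $P(y_j,\epsilon_0\Lambda_v^{-m})$. By Cauchy's inequalities, the entries of $\mathcal M$ have absolute value at most $2^{(2m+1)\ell}(\Lambda_v^m/\epsilon_0)^T$. Since $\ell\leq T$ and $N\kappa\leq RT$, we obtain
\begin{equation}\label{bad}
\log\|\Delta\|_v\leq\log R!+O(mRT).
\end{equation}

\smallskip
\noindent\textit{The place $\pp$.}
Here we improve on \eqref{good}. All the $y_j$ have the same reduction, so we may use one frame $\sigma$ for all of them. At $y_j$ use the coordinates $(u-u_j,z_2,\dots,z_k)$. The functions $s_\nu/\sigma$ are bounded by $1$ on the unit polydisc. Therefore
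$$s_\nu/\sigma=\sum_{\beta\in\Z_{\geq0}^{k-1}}g_{\nu\beta}(u)z^\beta,$$
where the $g_{\nu\beta}$ are power series with integral coefficients converging on the closed unit disc. The entries of $\mathcal M$ are the Taylor coefficients of $g_{\nu\beta}$ of order less than $T-|\beta|$ at the points $u_j$.

These entries do not change if we replace $g_{\nu\beta}$ by its remainder modulo the monic polynomial $\prod_j(u-u_j)^{T-|\beta|}$. The remainder has integral coefficients and degree less than $N(T-|\beta|)$. It follows that $\mathcal M$ is the product of an integral $R\times R$ matrix and a block diagonal matrix with one confluent Vandermonde block for each $|\beta|<T$. That block has determinant $\pm\prod_{i<j}(u_j-u_i)^{(T-|\beta|)^2}$. As $T\to\infty$,
$$\sum_{|\beta|<T}(T-|\beta|)^2\sim\frac{2T^{k+1}}{(k+1)!}\sim\frac{2\rho T}{k+1}.$$
So \eqref{axis} and \eqref{local} give
\begin{equation}\label{gain}
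\limsup_{\ell\to\infty}\frac{\log\|\Delta\|_\pp}{RT}\leq-\frac{N-1}{k+1}\log p+O(1).
\end{equation}

\smallskip
\noindent\textit{Conclusion.}
Divide \eqref{product} by $RT$ and let $\ell\to\infty$ with $N,m,\tau$ fixed. Then $(\log R!)/RT\to0$. By \eqref{good}, \eqref{bad} and \eqref{gain}, there are constants $c_2\geq c_1>0$ such that
\begin{equation}\label{main}
\frac1N\sum_{j=N+1}^{2N}\left(\frac{h_{L_m}(y_j)}{\tau}+\frac{h_{K_X}(y_j)}{k+1}\right)\geq c_1N-c_2m
\end{equation}
whenever \eqref{parameters} holds. For large $N$ choose
$$m=\Big\lfloor\frac{c_1N}{2c_2}\Big\rfloor,\qquad\tau=\Big\lfloor\frac{\exp(m/a)}{2N}\Big\rfloor.$$
Then \eqref{parameters} holds, $\tau$ grows exponentially with $N$, and the right side of \eqref{main} is at least $c_1N/2$. Since $m\leq N$, the height $h_{L_m}(y_j)$ is a sum of $2m+1$ terms $h_H(f^n(x))$ with $0\leq n\leq(2q+1)N$. As $\alpha_f(x)=1$, it grows subexponentially in $N$, so $h_{L_m}(y_j)/\tau\to0$ uniformly in $j$. By \eqref{sublinear}, the left side of \eqref{main} is therefore at most $o(N)$. This contradiction proves the theorem.
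\end{proof}

Theorem \ref{cy} completes the case of threefolds with trivial canonical class:

\begin{cor}
The Kawaguchi--Silverman conjecture holds for all surjective endomorphisms of smooth projective threefolds over $\overline{\Q}$ with $K_X\equiv0$.
\end{cor}

\begin{proof}
Lesieutre and Satriano \cite{LS} settle the endomorphisms of degree greater than $1$. They also reduce the case of automorphisms, through the Beauville--Bogomolov decomposition, to automorphisms of Calabi--Yau threefolds.
\end{proof}

Theorem \ref{slow} also gives exponential growth of heights in higher dimensions. An automorphism is called \textit{primitive} if it descends along no dominant rational map $X\dashrightarrow Z$ with $0<\dim Z<\dim X$.

\begin{cor}
Let $X$ be a smooth projective variety over $\overline{\Q}$ such that a positive multiple of $-K_X$ has a nonzero section. Let $f\in\Aut(X)$ be primitive with $\lambda_1(f)>1$, and suppose that $f^*$ is diagonalizable on $N^1(X)\otimes\C$. Then $\alpha_f(x)>1$ for every $x$ with Zariski dense forward orbit.
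\end{cor}

\begin{proof}
By Theorem \ref{arc}(2), $h_{K_X}$ is bounded above along the orbit. So if $\alpha_f(x)=1$, then $x$ lies on a slow curve. Its images have bounded degree, because $f^*$ is diagonalizable. Lemma \ref{family} then gives finitely many covering families of curves that are permuted by $f$, and all components of their members are slow. The quotient of $X$ by chains of these curves \cite{Cam}, \cite[IV.4.16]{Kol} is $f$-equivariant and has dimension less than $k$, so it is a point. By \cite[IV.3.13.3]{Kol}, slow curves then span $N_1(X)$. This contradicts $\lambda_1(f)>1$.
\end{proof}

Proposition \ref{equal} also applies to rationally connected threefolds with $-K_X$ pseudo-effective, since $\gamma$ is a product of nef classes. Together with \cite{MW}, it proves the conjecture for their automorphisms with $\lambda_1(f)\geq\lambda_2(f)$. Our argument does not cover threefolds with $K_X\cdot\gamma>0$, where the term $h_{K_X}$ in \eqref{main} may have the same order as the $p$-adic gain. Nor does it decide whether the assumption of \cite{LS} on $c_2(X)$ holds for every Calabi--Yau threefold.

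\end{document}
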